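# Isoparametric Hypersurfaces in Rank One Symmetric Spaces of Noncompact Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the isoparametric hypersurfaces of quaternionic hyperbolic spaces and of the Cayley hyperbolic plane, completing the classification in rank one symmetric spaces of noncompact type. We also show that in any locally rank one symmetric space the filtration by $k$-isoparametric hypersurfaces can drop only at multiples of three. In quaternionic space forms it ends at $k=9$, and this is optimal.

## 1. Introduction

A hypersurface $M$ of a Riemannian manifold $N$ is *isoparametric* if it and its nearby parallel hypersurfaces $M_t$ have constant mean curvature. Let $H_i$ be the $i$-th elementary symmetric function of the principal curvatures. Following Ge, Tang and Yan [GTY, Lemma 2.1], $M$ is *$k$-isoparametric* if $H_1,\dots,H_k$ are constant on each $M_t$, and *totally isoparametric* if all $H_i$ are. These classes of hypersurfaces form a filtration
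$$\mathscr I_1\supset\mathscr I_2\supset\cdots\supset\mathscr I_\infty .$$
In real space forms all its terms coincide, by Cartan [Ca]. Theorem 1.3 of [GTY] states that $\mathscr I_3=\mathscr I_5$ in locally rank one symmetric spaces, and that $\mathscr I_3=\mathscr I_\infty$ in complex space forms.

Isoparametric families are now classified in the compact rank one spaces. See [Chi] and its references for spheres, [Do, DG, DK] for $\mathbb CP^n$ and $\mathbb HP^n$, and the recent paper [DMR] for $\mathbb OP^2$. In the noncompact case, Cartan treated $\mathbb RH^n$, and Díaz-Ramos, Domínguez-Vázquez and Sanmartín-López [DDS] treated $\mathbb CH^n$. In $\mathbb HH^n$ and $\mathbb OH^2$ the homogeneous hypersurfaces are known [BT, DDR], there are inhomogeneous examples [DD, DDR], and isoparametric functions of a special rational form were classified in [CH]. To our knowledge the general problem has remained open in these spaces.

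Let $\mathbb F\in\{\mathbb C,\mathbb H,\mathbb O\}$ and $n\ge2$, with $n=2$ if $\mathbb F=\mathbb O$. Put
$$q=\dim\mathbb F-1,\qquad p=(n-1)(q+1),\qquad h=p+2q.$$
A choice of a base point and of a point $e$ at infinity identifies $\mathbb FH^n$ with a solvable group with Lie algebra $\mathfrak a\oplus\mathfrak v\oplus\mathfrak z$, where $\mathfrak v\cong\mathbb F^{n-1}$ and $\mathfrak z\cong\operatorname{Im}\mathbb F$. For a proper real subspace $\mathfrak w\subset\mathfrak v$, let $P_{\mathfrak w}$ be the subgroup with Lie algebra $\mathfrak a\oplus\mathfrak w\oplus\mathfrak z$. Díaz-Ramos and Domínguez-Vázquez [DD] showed that the tubes around $P_{\mathfrak w}$ are isoparametric. When $P_{\mathfrak w}$ is a hypersurface, "tube" means $P_{\mathfrak w}$ itself or a parallel hypersurface.

**Theorem 1.1.** *A connected hypersurface of $\mathbb FH^n$ is isoparametric if and only if it is congruent to an open part of one of the following:*

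1. *a horosphere;*
2. *a tube around a totally geodesic $\mathbb FH^k$, $0\le k<n$;*
3. *a tube around a totally geodesic $\mathbb RH^n\subset\mathbb CH^n$, $\mathbb CH^n\subset\mathbb HH^n$ or $\mathbb HH^2\subset\mathbb OH^2$;*
4. *a tube around some $P_{\mathfrak w}$.*

No completeness is assumed. For $\mathbb F=\mathbb C$ this is the theorem of [DDS]. The cases $\mathbb F=\mathbb H,\mathbb O$ are new, and one proof covers all three.

The next result holds for either sign of the curvature and contains both parts of [GTY, Theorem 1.3].

**Theorem 1.2.** *In a locally rank one symmetric space modelled on $\mathbb FH^n$ or $\mathbb FP^n$ one has $\mathscr I_1=\mathscr I_2$, $\mathscr I_{3s}=\mathscr I_{3s+2}$ for every $s\ge1$, and $\mathscr I_{3q}=\mathscr I_\infty$.*

Together, the two theorems determine the filtration in the noncompact spaces. Let $J_1,\dots,J_q$ be the complex structures of $\mathfrak v$ given by an orthonormal basis of $\mathfrak z$. For a unit vector $\xi\in\mathfrak w^\perp$, let $G_\xi$ be the Gram matrix of the projections of $J_1\xi,\dots,J_q\xi$ to $\mathfrak w^\perp$. Its eigenvalues are the squared cosines of the generalized Kähler angles of [DD]. Write $\sigma_j(G_\xi)$ for their elementary symmetric functions.

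**Theorem 1.3.**

(i) *The hypersurfaces 1–3 of Theorem 1.1 are totally isoparametric. A tube around $P_{\mathfrak w}$ is $k$-isoparametric if and only if $\sigma_j(G_\xi)$ is independent of $\xi$ whenever $3j\le k$.*

(ii) *In $\mathbb OH^2$ every isoparametric hypersurface is totally isoparametric.*

(iii) *In $\mathbb HH^n$ with $n\ge6$,*
$$\mathscr I_1=\mathscr I_2\supsetneq\mathscr I_3=\mathscr I_4=\mathscr I_5\supsetneq\mathscr I_6=\mathscr I_7=\mathscr I_8\supsetneq\mathscr I_9=\mathscr I_\infty .$$

Thus the number $5$ in [GTY, Theorem 1.3] and the number $9$ in the quaternionic case of Theorem 1.2 are both optimal. The case $k=\infty$ of (i) is in [DD]. We do not decide which inclusions are strict in $\mathbb HP^n$.

**Remark 1.1.** The proof of Theorem 1.1 starts from a Cartan identity valid at every complex focal radius. Such identities were known under semisimplicity or curvature-adaptedness hypotheses, by Hahn [Ha] and Koike [Ko]. We obtain ours as the vanishing of a residue, in the spirit of Veselov's treatment of the Stieltjes relations [Ve]. We then study the variety of hyperplanes dual to the focal submanifold. The pencil $A(\xi)$ below is the noncompact counterpart of one used in [DMR]. The auxiliary connection of Section 5 imitates the lift to anti-de Sitter space used in [DDS], but it exists for $\mathbb O$ as well.

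## 2. Jacobi fields and the filtration

This section fixes notation and proves Theorem 1.2 and the criterion in Theorem 1.3. For the standard facts on $N=\mathbb FH^n$ we refer to [BTV] and [Mo, §19].

We normalize the sectional curvature to lie in $[-4,-1]$. Each tangent vector $\xi\ne0$ lies in a unique $(q+1)$-dimensional subspace $\mathbb F\xi$ tangent to a *line*, that is, to a totally geodesic $\mathbb FH^1$. For a unit vector $\xi$, write $\xi^\perp=V_1\oplus V_2$ with $V_1=(\mathbb F\xi)^\perp$ and $V_2=\mathbb F\xi\cap\xi^\perp$. Subscripts $1,2$ denote components. The Jacobi equation is $J''=E^2J$, where $E=\operatorname{diag}(I_p,2I_q)$.

Define an algebraic curvature tensor $\mathcal K$ and symmetric forms $K_\xi$ by
$$R(X,Y,Y,X)=-|X\wedge Y|^2-3\mathcal K(X,Y,Y,X),\qquad K_\xi(X,Y)=\mathcal K(X,\xi,\xi,Y).$$
Then $K_\xi(X,X)=K_X(\xi,\xi)$, and this equals $|X_2|^2$ when $|\xi|=1$.

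For a hypersurface $M$ with shape operator $S$, the Jacobi tensor along the normal geodesic $\gamma_x$ is
$$Y(t)=\cosh Et-E^{-1}\sinh(Et)\,S.$$
Put $\theta(x,t)=\det Y(t)$. Since $\theta'/\theta=-H_1$, the hypersurface is isoparametric exactly when $\theta$ is independent of $x$.

***Proof of Theorem 1.2.*** Let $\mathcal D(u,\delta)=\sum_j\mathcal D_j(u)\delta^j$ be the determinant of $Y$ with the $V_1$-rows evaluated at time $u$ and the $V_2$-rows at time $u+\delta$. By the addition formulae,
$$\theta\sum_i(-\varepsilon)^iH_i=\det(Y+\varepsilon Y')=(1-\varepsilon^2)^{p/2}(1-4\varepsilon^2)^{q/2}\,\mathcal D\big(t+\operatorname{artanh}\varepsilon,\ \delta(\varepsilon)\big),$$
where
$$\delta(\varepsilon)=\tfrac12\operatorname{artanh}2\varepsilon-\operatorname{artanh}\varepsilon=\varepsilon^3+O(\varepsilon^5).$$
For $k\ge1$, $M$ is $k$-isoparametric if and only if the left side is independent of $x$ modulo $\varepsilon^{k+1}$. Substituting $t=u-\operatorname{artanh}\varepsilon$, we obtain
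$$M\in\mathscr I_k\iff \mathcal D_j\text{ is independent of }x\text{ whenever }3j\le k. \tag{2.1}$$
Moreover, $\mathcal D/\cosh^q2\delta$ is a polynomial of degree at most $q$ in $\tanh2\delta$. So $\mathcal D_0,\dots,\mathcal D_q$ determine $\mathcal D$, and the theorem follows. In positive curvature, replace the hyperbolic functions by circular ones. $\square$

Now let $P$ be a submanifold of dimension $d$ and codimension $c$, with tangent space $T$ and normal space $\nu$. For $\xi\in\nu$ we regard $S_\xi$ and $K_\xi$ as operators on $T$ and put
$$A(\xi)=I-S_\xi+K_\xi .$$
For a unit normal $\xi$, the $P$-Jacobi fields have initial data
$$(J,J')=(X,\ \eta-S_\xi X),\qquad X\in T,\quad \eta\in\nu\cap\xi^\perp. \tag{2.2}$$
Their determinant, with rows evaluated at $u$ and $u+\delta$ as above, is
$$\sinh^pu\,\big(\tfrac12\sinh(2u+2\delta)\big)^q\det(\alpha_1I+\alpha_2K_\xi-S_\xi), \tag{2.3}$$
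where $\alpha_1=\coth u$ and $\alpha_1+\alpha_2=2\coth(2u+2\delta)$. For $\delta=0$ we have $\alpha_1\alpha_2=1$, and (2.3) becomes
$$\sinh^{c-1}u\,\cosh^{d+q}u\,\det A(\xi\tanh u). \tag{2.4}$$

We use the Siegel coordinates $(V,Z,t)\in\mathfrak v\times\mathfrak z\times\mathbb R_+$ centred at $e$. They extend to a chart of $\mathbb FP^n\supset N$ in which $\partial N\setminus\{e\}=\{t=0\}$. The dilations $(\varepsilon V,\varepsilon^2Z,\varepsilon^2t)$ are isometries, and the lines through $e$ are the sets $V=\text{const}$.

For a submanifold $C\subset\mathfrak v$ put $P_C=\{V\in C\}$. Its normal vectors lie in $\mathfrak v$. Define $\pi_\xi:\mathfrak v\to\mathfrak z$ by $\langle\pi_\xi V,Z\rangle=\langle J_Z\xi,V\rangle$. The Levi-Civita connection of the solvable group gives, at the identity and for a tangent vector $X=(a,V,Z)$,
$$S_\xi(X,X)=2\langle\pi_\xi V,Z\rangle+S^C_\xi(V,V),\qquad K_\xi(X,X)=|\pi_\xi V|^2.$$
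Here $S^C$ is the Euclidean shape operator of $C$. Completing the square in $Z$ yields
$$\det A(\xi)=\det(I-S_\xi^C). \tag{2.5}$$

**Proposition 2.1.** *A tube around $P_{\mathfrak w}$ is $k$-isoparametric if and only if $\sigma_j(G_\xi)$ is independent of $\xi$ whenever $3j\le k$.*

*Proof.* Completing the square in the same way gives
$$\det(\alpha_1I+\alpha_2K_\xi-S_\xi)=\alpha_1^d\det\big(I+s(I-G_\xi)\big),\qquad s=(\alpha_1\alpha_2-1)/\alpha_1^2.$$
As a function of $\delta$, $s$ has a simple zero at $0$. Apply (2.1) and (2.3). $\square$

***Examples.*** Let $B_1,B_2,B_3$ be real skew-symmetric $l\times l$ matrices. For small $\varepsilon$, the matrix $I+\varepsilon(\mathbf iB_1+\mathbf jB_2+\mathbf kB_3)$ is the quaternionic Gram matrix of a basis of $\mathbb H^l$. If $l\le n-1$, take $\mathfrak w^\perp$ to be the real span of this basis. Then $G_\xi$ has the eigenvalues of $\varepsilon^2(\langle B_a\xi,B_b\xi\rangle)$. Let $J$ be the rotation of $\mathbb R^2$ by $\pi/2$.

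(a) On $\mathbb R^2\oplus\mathbb R$ take $B_1=J\oplus0$ and $B_2=B_3=0$. Then $\sigma_1$ is not constant.

(b) On $\mathbb R^2\oplus\mathbb R^2$ take $B_1=J\oplus0$, $B_2=0\oplus J$ and $B_3=0$. Then $\sigma_1$ is constant and $\sigma_2$ is not.

(c) Let the $B_a$ be the standard generators of $\mathfrak{so}(3)$ acting on traceless symmetric $3\times3$ matrices, so $l=5$. The invariants $\sigma_1,\sigma_2$ have degrees $2$ and $4$, so they are constant on the unit sphere. The invariant $\sigma_3$ is a nonzero multiple of the discriminant, which is not constant.

## 3. Cartan's identity at complex focal radii

The aim of this section is to locate the complex zeros of $\theta$. The first lemma holds for every hypersurface $M\subset N$. We regard $\theta$ as a function on a neighbourhood of $M$, with normal coordinates $(x,t)$.

**Lemma 3.1.** *Along the normal geodesic through $x_0\in M$, the function $U=\theta^{1/2}\Delta\theta^{-1/2}+h^2/4$ is rational in $e^t$. Moreover $\oint U\,dt=0$ over every closed curve in $\mathbb C/2\pi i\mathbb Z$ avoiding the zeros of $\theta(x_0,\cdot)$.*

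*Proof.* In normal coordinates the metric coefficients are Laurent polynomials in $e^t$. So $U$ is rational in $e^t$, has poles only at zeros of $\theta(x_0,\cdot)$, and depends continuously on a finite jet of $M$. We may therefore perturb $M$ and assume that $E+S$ is invertible at $x_0$. Then $x\mapsto\gamma_x(-\infty)$ is a local diffeomorphism into $\partial N$.

Let $\phi(\cdot,x)$ be the Busemann function of $\gamma_x(-\infty)$, normalized by $\phi(\gamma_x(t),x)=t$. Differentiating this identity shows that $x$ is a critical point of $\phi(\gamma_x(t),\cdot)$, with Hessian $-\phi_{xy}Y(t)$. The Hessian is nondegenerate for small $t$, because the gradient of a Busemann function at a point depends diffeomorphically on its centre.

Since $|\nabla\phi|=1$ and $\Delta\phi=h$, the integral
$$u_\lambda(y)=\int_Me^{(i\lambda-h/2)\phi(y,x)}a(x)\,dx$$
satisfies $\Delta u_\lambda=-(\lambda^2+h^2/4)u_\lambda$. Take $a$ supported near $x_0$. Stationary phase with parameters [Hö, §7.7] gives an expansion
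$$u_\lambda\sim\text{const}\cdot\lambda^{-\dim M/2}e^{i\lambda t}\big(a_0+a_1/(i\lambda)+\cdots\big),$$
which can be differentiated termwise. Hence
$$2a_0'+(\theta'/\theta)a_0=0,\qquad 2a_1'+(\theta'/\theta)a_1+(\Delta+h^2/4)a_0=0.$$
We can choose $a$ so that $a_0=\theta^{-1/2}$ near $x_0$. Then $U=-2(a_1/a_0)'$.

The ratio $a_1/a_0$ is a polynomial in the inverse Hessian and in the $x$-derivatives of positive order of $\phi$ and $\log a$. For unit vectors $\xi,\zeta$ at a point, the Busemann function centred at the endpoint of $\zeta$ takes at $\exp t\xi$ the value
$$\tfrac12\log\big(\cosh^2t-2\cosh t\sinh t\,\langle\zeta,\xi\rangle+\sinh^2t\,|\mathrm{pr}_{\mathbb F\xi}\zeta|^2\big),$$
up to a constant. At $\zeta=-\xi$ the argument of the logarithm is $e^{2t}$. So the derivatives in question are Laurent polynomials in $e^t$, and $a_1/a_0$ is rational in $e^t$. Thus $U$ has a single-valued primitive. $\square$

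**Proposition 3.2.** *Let $M$ be connected and isoparametric, and not contained in a horosphere. Then $\theta(t)=\mathrm{const}\cdot\prod_j\sinh^{m_j}(t-t_j)$, where the $t_j$ are distinct modulo $\pi i$ and $\sum m_j=h$. For every $j$,*
$$\sum_{l\ne j}m_l\coth(t_j-t_l)=0. \tag{3.1}$$
*All the $t_j$ have the same real part.*

*Proof.* Put $\psi=\theta'/\theta$. Then $4U=h^2-\psi^2-2\psi'$, so all periods of $\psi^2-h^2$ vanish. Integrating over the circles $\operatorname{Re}t=\pm r$ and letting $r\to\infty$ gives $\psi(\pm\infty)^2=h^2$. Now $e^{ht}\theta$ is a polynomial of degree at most $h$ in $e^{2t}$. So either $\theta=e^{\pm ht}$, or $\theta$ has the stated product form.

In the first case, orient $M$ so that $\theta=e^{-ht}$. Since $\theta$ has no positive zero, $S<E\coth Et$ for all $t>0$, and hence $S\le E$. As $\operatorname{tr}S=h=\operatorname{tr}E$, we get $S=E$. Then $Y=e^{-Et}$, the endpoint $\gamma_x(+\infty)$ is constant, and $M$ lies in a horosphere.

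In the second case, (3.1) is the vanishing of the residue of $\psi^2$ at $t_j$. The real part of $\coth t$ has the sign of $\operatorname{Re}t$. Applying (3.1) to a zero with largest real part proves the last assertion. $\square$

## 4. The focal submanifold and its dual

From now on $M$ is as in Proposition 3.2. It has constant mean curvature, so it is real analytic. It therefore suffices to identify one open piece of $M$, and we shall shrink it freely.

Shift $t$ so that all $t_j$ are imaginary. The order of a real zero of $\theta$ equals the nullity of $Y$ there. So the parallel displacement to $t=0$ has constant rank, and $M$ is part of a tube around a submanifold $P$, possibly a hypersurface. It corresponds to an open subset $\Lambda$ of the unit normal bundle of $P$.

By (2.4), the polynomial $\chi(\tau)=\det A(\tau\xi)$ is independent of $\xi\in\Lambda$. It does not vanish at $\pm1$, since $\theta$ grows like $e^{h|t|}$. So its roots are imaginary. As $\det A$ is a polynomial on each normal space,
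$$\det A(\xi)=\chi(|\xi|)=\prod_j(1+a_j^2|\xi|^2)^{\mu_j}\qquad\text{for all }\xi\in\nu, \tag{4.1}$$
with distinct $a_j>0$. The product may be empty. Consequently
$$A(\xi)>0\ \text{ for all }\xi\in\nu,\qquad S_\xi=0\ \text{ as a form on }\ker K_\xi=T\cap V_1. \tag{4.2}$$
The second assertion follows by applying the first to all real multiples of $\xi$. Let $\rho$ be the maximal rank of $K_\xi$ on $T$, and assume that it is attained throughout $\Lambda$.

### The space of hyperplanes

A *hyperplane* is a totally geodesic $\mathbb FH^{n-1}$ in $N$. Let $N^*$ be the manifold of hyperplanes. For a unit vector $\xi$ at $x$, let $w$ be the hyperplane through $x$ orthogonal to $\mathbb F\xi$. In the complexification of $N$, the geodesic symmetry at $\exp_x(\frac{\pi i}2\xi)$ is the reflection in $w$. These points therefore realize $N^*$ as another real form.

We give $N^*$ the negative $g$ of the holomorphic metric. It is a pseudo-Riemannian symmetric space of index $q+1$, with curvature
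$$R(X,Y,Y,X)=|X\wedge Y|^2+3\mathcal K(X,Y,Y,X),$$
where $\mathcal K$ is extended holomorphically. Vectors of negative norm are called timelike.

The geodesic flow at time $\pi i/2$ is an equivariant diffeomorphism $(x,\xi)\mapsto(w,z)$ from the unit tangent bundle of $N$ onto the unit timelike bundle of $N^*$. It sends Jacobi data $(J,J')$ to $(iJ_1'-J_2,\ iJ_1-J_2')$. We may thus write $z^\perp=V_1\oplus V_2$, with $g$ positive on $V_1$ and negative on $V_2$. The variations of $w$ and $z$ are then
$$y=(J_1',J_2),\qquad y'=(J_1,J_2'),\qquad\text{and}\qquad K_z(y,y)=|J_2|^2. \tag{4.3}$$

The space $T_wN^*$ is the Hermitian space $\mathbb F^{n-1,1}$; for $\mathbb O$ it is the spin module of $\operatorname{Spin}(8,1)$. Its $\mathbb F$-lines are the points of the projective closure of $w$. This defines an analytic submersion $\Pi:TN^*\setminus0\to\mathbb FP^n$ with $\Pi(w,z)=x$. Timelike vectors go to $N$ and null vectors go to $\partial N$. We need three properties.

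**(F1)** If $d\Pi(\dot w,\dot z)=0$, then $\dot w\perp\mathbb Fz$. If also $\dot w=0$, then $\dot z\in\mathbb Fz$. The first statement follows from (4.3) for timelike $z$, and by continuity for null $z$.

**(F2)** Let $v$ be null and $e=\Pi(w,v)$. With a base point in $w$, the root space grading of the isometry algebra restricts to $T_wN^*=\mathfrak q_{-1}\oplus\mathfrak q_0\oplus\mathfrak q_1$, where $\mathfrak q_1=\mathbb Fv\subset\mathfrak v$. In suitable coordinates,
$$g(y,y)=|y_0|^2-2\operatorname{Re}(\bar y_{-1}y_1),\qquad v=(0,0,1),\qquad K_v(y,y)=|\beta y|^2,\quad \beta y=\operatorname{Im}y_{-1}\in\mathbb R^q.$$
Thus $\mathbb Fv=\beta^*\mathbb R^q\oplus\mathbb Rv$ is totally null, $\beta\beta^*=0$, and $(\mathbb Fv)^\perp$ is positive semidefinite.

**(F3)** Each $\kappa\in\mathfrak z$ fixes this $w$ and has degree two for the grading. So $\kappa z\in\mathbb Fv$ depends only on $z$ modulo $(\mathbb Fv)^\perp$, and $\exp(s\kappa)z=z+s\kappa z$. For timelike $z$, the map $\kappa\mapsto\kappa z$ is an isomorphism onto $\mathbb Fv\cap z^\perp$, because $\kappa\neq0$ has no zero in $N$. If $B$ is the unit field on $N$ pointing to $e$, then $\kappa\in\mathbb FB\cap B^\perp$ and $\nabla_\kappa\kappa=2|\kappa|^2B$.

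### The dual variety

Consider the map $\Phi:\Lambda\to N^*$, $(x,\xi)\mapsto w$. By (2.2) and (4.3), the kernel of $d\Phi$ consists of the pairs $(X,\eta)$ with $X\in\ker K_\xi$ and $\eta-S_\xi X\in V_2$. By (4.2), for such $X$ the vector $S_\xi X$ lies in the projection of $V_2$ to $T$. Also $\dim(\nu\cap V_2)=q-\rho$. So the kernel has dimension $(d-\rho)+(q-\rho)$.

Hence $P^*=\Phi(\Lambda)$ is a submanifold. Write
$$W=T_wP^*,\qquad L=W^\perp,\qquad\mathcal R=W\cap L,\qquad m=\dim\mathcal R,$$
and assume that $m$ is constant. Then
$$\dim W=c-1+2\rho-q,\qquad\dim(L\cap\mathbb Fz)=\dim(\nu\cap\mathbb F\xi)=q+1-\rho. \tag{4.4}$$
The subspace $W_1=W\cap V_1$ has codimension $\rho$ in $W$. By counting dimensions, it is the image under $d\Phi$ of the vectors with $X=0$.

The set $\Lambda$ is identified with an open set of unit timelike vectors of the bundle $L$. We call their positive multiples *admissible*. For $z\in L$, let $C_z(y,\tilde y)=g(z,\nabla_y\tilde y)$ be the second fundamental form of $P^*$.

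**Lemma 4.1.**

(a) *$L$ has negative index $q+1-\rho$ and positive index $d-\rho-m$.*

(b) *$C_z(\mathcal R,\mathcal R)=0$ for all $z\in L$. Hence for $v\in\mathcal R$ there is $u=u(z,v)\in W$, unique modulo $\mathcal R$, with $g(u,\cdot)=C_z(v,\cdot)$ on $W$.*

(c) *For admissible $z$, the form $Q_z(v)=K_z(v,v)+g(u,u)$ is nonnegative on $\mathcal R$. If $Q_z(v)=0$, then $C_z(u,u)+2K_z(v,u)=0$.*

(d) *If $\chi=1$ and $Q_z$ is positive definite, then $m=\rho$ and $W$ is positive semidefinite.*

*Proof.* For $z\in\Lambda$ consider the pencil $A^*_\tau=\tau^2K_z-\tau C_z-g$ on $W$. In the notation (4.3), $C_z(y,\cdot)=-g(y',\cdot)$. By (4.2), $C_z$ vanishes on $W_1\times W_1$, so $A_\tau^*=-g$ is negative definite there. The Schur complement of this block is $\tau^2$ times a positive definite form, plus $O(\tau)$. So $\det A_\tau^*$ has degree $2\rho$, and for large $|\tau|$ the form $A^*_\tau$ has negative index $\dim W-\rho$.

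Suppose that $y\ne0$ lies in the kernel of $A_\tau^*$ for some complex $\tau\ne0$. The Jacobi fields with $y=0$ realize every $y'\in L\cap z^\perp$. So we can choose the Jacobi field representing $y$ to satisfy
$$J_1'=\tau J_1,\qquad J_2'=(\tau+\tau^{-1})J_2.$$
Then $X=J(0)\neq0$, and the tangential part of (2.2) gives $A(-\xi/\tau)X=0$. Thus $\chi(-1/\tau)=0$. In particular $A^*_\tau$ is nondegenerate for all real $\tau\ne0$, with negative index $\dim W-\rho$.

Choose a complement $W_0\supset W_1$ of $\mathcal R$ in $W$. For small $\tau$, the form $A_\tau^*|_{W_0}$ has the signature of $-g$, whose negative index is at least $\dim W_1=\dim W-\rho$. So equality holds. This determines the signature of $W$, hence that of $L$, and proves (a). It also shows that the Schur complement $\Sigma_\tau$ on $\mathcal R$ is positive definite for small $\tau$ of either sign.

Now $\Sigma_\tau(v,v)=-\tau C_z(v,v)+O(\tau^2)$, which proves (b), since admissible vectors span $L$. Next, with $u\in W_0$,
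$$\Sigma_\tau(v,v)=A_\tau^*(v-\tau u,v-\tau u)+O(\tau^4)=\tau^2Q_z(v)-\tau^3\big(C_z(u,u)+2K_z(v,u)\big)+O(\tau^4).$$
This proves (c). Adding $\tilde v\in\mathcal R$ to $u$ changes the last bracket by $2Q_z(v,\tilde v)$, so the choice of $u$ does not matter.

Under the hypotheses of (d), $\det A^*_\tau$ has no nonzero root and vanishes to order $2m$ at $0$. Its degree is $2\rho$, so $m=\rho$ and $W=W_1\oplus\mathcal R$. $\square$

## 5. Null geodesics in the dual variety

In this section we assume $m>0$. We prove that $\mathcal R$ lies in a single $\mathbb F$-line and that $Q_z$ is positive definite. Both facts come from the impossibility of a totally null subspace of dimension greater than $q+1$.

Let $V$ be a section of $\mathcal R$. By Lemma 4.1(b), $\nabla_VV\in W$. For a tangent field $Y$,
$$g(\nabla_VV,Y)=-g(V,\nabla_VY)=-g(V,\nabla_YV)=0.$$
So $\nabla_VV\in\mathcal R$. Hence a geodesic of $N^*$ with initial velocity in $\mathcal R$ stays in $P^*$ for a short time, with velocity in $\mathcal R$.

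Fix such a geodesic $w(s)$, with velocity $v\ne0$. Trivialize $TN^*$ along it by parallel transport, so that $v$, $\mathbb Fv$ and $\beta$ are constant. Variations through geodesics of the same kind give Jacobi fields $y$ that span $W$ and satisfy
$$y''=-3\beta^*\beta y,\qquad g(y',\cdot)=-C_v(y,\cdot)\ \text{ on }W.$$

Put $\widehat T=TN^*\oplus\mathbb R^q$, with the second summand positive definite, and $\widehat W=W\oplus\mathbb R^q$. Then $\widehat T$ has index $q+1$ and $\widehat W^\perp=L$. Define a metric connection along the geodesic by
$$D(y,a)=(y'+\beta^*a,\ a'-\beta y).$$
The fields $\hat y=(y,a)$, with $y$ as above and $a'=2\beta y$, span $\widehat W$. They satisfy $D^2\hat y=0$ because $\beta\beta^*=0$. For two such fields, the form
$$b\big((y,a),(\tilde y,\tilde a)\big):=\langle D(y,a),(\tilde y,\tilde a)\rangle=-C_v(y,\tilde y)+\langle a,\beta\tilde y\rangle+\langle\beta y,\tilde a\rangle$$
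is symmetric. For a section $z$ of $L$, differentiating $\langle z,\hat y\rangle=0$ gives
$$\langle D^iz,\hat y\rangle=-i\,\langle D^{i-1}z,D\hat y\rangle. \tag{5.1}$$
If $D^{i-1}z\in\widehat W$, the right side equals $-i\,b(D^{i-1}z,\hat y)$.

Call a section $z$ of $L$ *parallel* if $z'\in W$. Equivalently, $z'=-u(z,v)$ modulo $\mathcal R$, so parallel sections exist with any initial value. For them,
$$Dz=(-u,-\beta z)\in\widehat W,\qquad |Dz|^2=Q_z(v).$$

**Lemma 5.1.** *Let $z$ be a parallel section of $L$.*

(a) *If $i\geq1$ and $D^{i-1}z,D^iz\in\widehat W$ for all $s$, then $D^{i+1}z\in\widehat W$.*

(b) *If $D^2z\in\widehat W$ for all $s$, then $z(0)$ is not timelike. If $z(0)$ is null, it lies in $\mathbb Fv$.*

*Proof.* (a) Let $k$ be any parallel section of $L$. From $\langle k,D^{i-1}z\rangle=\langle k,D^iz\rangle=0$ we get $\langle Dk,D^{i-1}z\rangle=0$. Differentiate this and use (5.1) twice:
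$$0=\langle D^2k,D^{i-1}z\rangle+\langle Dk,D^iz\rangle=-(2+i)\,b(Dk,D^{i-1}z).$$
So both terms vanish, and $\langle k,D^{i+1}z\rangle=-\langle Dk,D^iz\rangle=0$.

(b) By (a), $D^iz\in\widehat W$ for all $i\ge1$. Hence $\langle z,D^iz\rangle=0$ identically. Differentiating repeatedly, $\langle D^iz,D^jz\rangle=0$ whenever $i+j\ge1$. So the vectors $D^iz(0)$, $i\ge1$, span a totally null subspace $\mathcal N_0\subset\widehat W$, orthogonal to $z(0)$ and to $v$.

Let $\mathrm{pr}:\widehat T\to\mathbb R^q$ be the projection, put $\Gamma=\mathrm{pr}\,\mathcal N_0$, and extend $\beta$ by zero on $\mathbb R^q$. Taking $\hat y=(0,a)$ with $a$ constant in (5.1) gives
$$\mathrm{pr}\,D^iz=-i\,\beta D^{i-1}z.$$
So $\beta$ maps $\mathcal N_0+\mathbb Rz(0)$ into $\Gamma$. It follows that
$$\mathcal N=\mathcal N_0+\beta^*(\Gamma^\perp)+\mathbb Rv$$
is totally null and orthogonal to $z(0)$. Its dimension is at least $\dim\Gamma+(q-\dim\Gamma)+1=q+1$, which is the index of $\widehat T$. Hence $\mathcal N^\perp/\mathcal N$ is positive definite, and
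$$\mathcal N\cap\ker\mathrm{pr}=\beta^*(\Gamma^\perp)\oplus\mathbb Rv\subset\mathbb Fv.$$
Since $z(0)\in\mathcal N^\perp\cap\ker\mathrm{pr}$, both assertions follow. $\square$

**Corollary 5.2.** *For $0\ne v\in\mathcal R$ we have $\mathcal R\subset\mathbb Fv$. Moreover $Q_{z+\tilde v}(v)=Q_z(v)$ for all $z\in L$ and $\tilde v\in\mathcal R$.*

*Proof.* A section $\tilde v$ of $\mathcal R$ along the geodesic is parallel, by Lemma 4.1(b), and lies in $\widehat W$. Lemma 5.1(a) with $i=1$ gives $D^2\tilde v\in\widehat W$, so $\tilde v\in\mathbb Fv$ by Lemma 5.1(b). Also $\langle D\tilde v,Dk\rangle=-\langle D^2\tilde v,k\rangle=0$ for every parallel $k$, including $k=\tilde v$. This is the second assertion. $\square$

**Proposition 5.3.** *After shrinking $\Lambda$, the form $Q_z$ is positive definite on $\mathcal R$.*

*Proof.* We may assume that $Q_z$ has constant rank. Suppose that it has a kernel. On the manifold of triples $(w,z,v)$ with $z$ admissible and $v\in\mathcal R$, consider the function $f=Q_z(v)\ge0$. Its zero set $\mathcal Z$ is a submanifold.

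Choose $u(z,v)$ in a smooth complement of $\mathcal R$. Let $\mathcal X$ be the vector field that moves $w$ along the geodesic with velocity $v$, and moves $z$ by $z'=-u$. By (5.1),
$$\mathcal Xf=-4b(Dz,Dz)=4F,\qquad F=C_v(u,u)-2K_v(z,u).$$

We claim that $\mathcal X$ is tangent to $\mathcal Z$. The function $f$ is a nondegenerate quadratic form in the directions $\mathcal R/\ker Q_z$ transverse to $\mathcal Z$. So it suffices to show that, at a point of $\mathcal Z$, the derivative of $F$ with respect to $v$ vanishes in every direction $\tilde v\in\mathcal R$. With $\tilde u=u(z,\tilde v)$, this derivative is
$$\dot F=C_{\tilde v}(u,u)+2C_v(u,\tilde u)-2K_v(z,\tilde u)-2\mathcal K(z,v,\tilde v,u)-2\mathcal K(z,\tilde v,v,u).$$

Extend $v,\tilde v$ to sections $V,\tilde V$ of $\mathcal R$, extend $u$ to a tangent field $Y$, and put $\omega=\nabla_{\tilde v}V\in W$. Differentiating $g(V,\tilde V)=0$ shows that $g(\omega,\cdot)=-C_v(\tilde v,\cdot)=C_{\tilde v}(v,\cdot)$ on $W$. Thus $u(z+t\tilde v,v)=u+t\omega$ modulo $\mathcal R$.

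By Corollary 5.2, the identity in Lemma 4.1(c) holds at $z+t\tilde v$ for small $t$. Its derivative at $t=0$ is
$$0=C_{\tilde v}(u,u)+2C_z(u,\omega)+2K_z(v,\omega)+2\mathcal K(v,z,\tilde v,u)+2\mathcal K(v,\tilde v,z,u). \tag{5.2}$$

A second identity comes from the fact that $f$ has a minimum at our point. Move $w$ with velocity $\tilde v$, move $z$ with $z'=-\tilde u$, and let $v$ follow $V$. The value of $f$ is the critical value in $u$ of $K_z(v,v)+2C_z(v,u)-g(u,u)$. So, to first order,
$$f=K_z(V,V)+2g(z,\nabla_YV)-g(Y,Y).$$
The derivatives of the three terms are given by
$$\begin{aligned}
\tfrac12K_z(V,V)'&=K_z(v,\omega)-K_v(z,\tilde u),\\
g(z,\nabla_YV)'&=C_v(u,\tilde u)+C_z(u,\omega)+3\mathcal K(\tilde v,u,v,z)+g(u,[\tilde V,Y]),\\
\tfrac12g(Y,Y)'&=-C_{\tilde v}(u,u)+g(u,[\tilde V,Y]).
\end{aligned}$$
In the second line we commuted $\nabla_{\tilde V}$ with $\nabla_Y$, and used that $\nabla_{\tilde V}V$ is tangent to $P^*$. Hence
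$$0=C_{\tilde v}(u,u)+C_v(u,\tilde u)+C_z(u,\omega)+K_z(v,\omega)-K_v(z,\tilde u)+3\mathcal K(v,z,\tilde v,u). \tag{5.3}$$
Twice the right side of (5.3), minus the right side of (5.2), equals
$$\dot F+2\big(\mathcal K(v,z,\tilde v,u)+\mathcal K(z,\tilde v,v,u)+\mathcal K(\tilde v,v,z,u)\big).$$
The bracket vanishes by the Bianchi identity. So $\dot F=0$, and the claim is proved.

An integral curve of $\mathcal X$ in $\mathcal Z$ with $v\ne0$ gives a parallel admissible section $z$ with $Q_z(v)\equiv0$. For each $s$, the quadratic form $k\mapsto Q_k(v)$ on $L$ has a local minimum at $z(s)$. Therefore $\langle D^2z,k\rangle=-\langle Dz,Dk\rangle=0$ for every parallel $k$, and so $D^2z\in\widehat W$. Since $z$ is timelike, this contradicts Lemma 5.1(b). $\square$

## 6. The classification

We now identify $P$, according to whether the product in (4.1) is empty or not.

**Proposition 6.1.** *If $\chi=1$, then an open piece of $P$ lies, as an open set, in a totally geodesic $\mathbb FH^k$ or in a submanifold congruent to some $P_{\mathfrak w}$.*

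*Proof.* If $\rho=0$, then $\mathbb F\xi\subset\nu$ for every normal $\xi$, and $S_\xi=0$ by (4.2). So $P$ is open in an $\mathbb FH^k$.

Let $\rho>0$. By Proposition 5.3 and Lemma 4.1(d), $m=\rho$ and $W=W_1\oplus\mathcal R$ is positive semidefinite. Fix $(w,z)\in\Lambda$ and $0\ne v\in\mathcal R$, and put $e=\Pi(w,v)$. By (F3) there is $\kappa\in\mathfrak z$ with $\kappa z=v$. We first show that the Killing field $\kappa$ is tangent to $P$ on an open set.

Let $V,\tilde V$ be sections of $\mathcal R$, with $V\ne0$. The vector $\nabla_V\tilde V$ lies in $W$. By Corollary 5.2 it also lies in $\mathbb FV$, so it is null and belongs to $\mathcal R$. Thus $\mathcal R$ is integrable with totally geodesic leaves. The leaf $\mathcal F$ through $w$ consists locally of the points $\exp(Y)w$ with $Y\in\mathcal R_w\subset\mathfrak v$. Each $\exp(Y)$ commutes with $\kappa$ and carries $\mathcal R_w$ to the corresponding fibre of $\mathcal R$. We use it to identify tangent spaces along $\mathcal F$.

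Since $W=W_1\oplus\mathcal R$, and $W_1$ is the image of the fibre directions of $\Lambda\to P$, the projection $\Phi^{-1}(\mathcal F)\to P$ is a submersion. Take $(w',z')\in\Phi^{-1}(\mathcal F)$ near $(w,z)$, lying over $x'\in P$. The space $L_{w'}\cap\mathbb Fz'$ is negative definite of dimension $q+1-\rho$. By (F2) it injects into
$$T_wN^*/(\mathbb Fv)^\perp=(\mathbb Fv)^*.$$
Its image lies in the annihilator of $\mathcal R$, which has the same dimension and contains the class of $z$. So there is $z''\in L_{w'}\cap\mathbb Fz'$, close to $z$, with $z''\equiv z$ modulo $(\mathbb Fv)^\perp$. By (F3),
$$\exp(s\kappa)z''=z''+sv\in L_{w'}.$$
Applying $\Pi$ gives $\exp(s\kappa)x'\in P$ for small $s$. The points $x'$ fill an open subset of $P$, as required.

It follows that $\kappa$ is tangent to $P^*$ on an open set. Suppose that a hyperplane $w'$ in this set does not have $e$ in its boundary. Then some geodesic from $e$ meets $w'$ orthogonally. Along it, $\kappa$ is a Jacobi field with $J,J'\in V_2$ and $J\ne0$. By (4.3), the value of $\kappa$ at $w'$ is timelike. This is impossible, since $W$ is positive semidefinite.

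So all these hyperplanes pass through $e$. This means that $\mathbb FB\perp\xi$ on an open subset of $\Lambda$, and hence $\mathbb FB\subset T$. Locally, therefore, $P=P_C$ for a submanifold $C\subset\mathfrak v$. By (2.5), $\det(I-S_\xi^C)=1$ for all $\xi$. So $S^C=0$, and $C$ is open in an affine subspace. $\square$

**Proposition 6.2.** *If $\chi\ne1$, then $P$ is open in a totally geodesic $\mathbb RH^n\subset\mathbb CH^n$, $\mathbb CH^n\subset\mathbb HH^n$ or $\mathbb HH^2\subset\mathbb OH^2$.*

*Proof.* We proceed in three steps.

*Step 1: $L$ contains a spacelike vector.* By Lemma 4.1(a) we must exclude $d=\rho+m$.

Suppose first that $m=0$ and $d=\rho$. Then $\chi$ has degree $2d$, so $K_\xi$ is invertible on $T$ for every normal $\xi\ne0$, and $1\le d\le q$. Take $0\ne X\in T$. Since $\dim(T+\mathbb FX)\le2q<\dim N$, there is $\xi\ne0$ orthogonal to $T+\mathbb FX$. Then $K_\xi X=0$, a contradiction.

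Suppose next that $m>0$ and $d=\rho+m$. Let $e$ be the boundary point determined by $\mathcal R$, as in Corollary 5.2. For $v\in\mathcal R$ choose $\kappa_v\in\mathfrak z$ with $\kappa_vz=v$. By (F3), the orbit of $\kappa_v$ through $x$ lies locally in $P$. The vectors $\kappa_v(x)$ form an $m$-dimensional subspace of $T\cap\mathbb FB$ orthogonal to $B$.

The line through $x$ and $e$ lies in $w$, so $T\cap\mathbb FB\subset\ker K_\xi$. This kernel has dimension $m$. Hence $B\perp T\cap\mathbb FB$, and some normal vector $\eta$ has $\mathbb FB$-component equal to $B$. For a unit vector $X=\kappa_v(x)$, (F3) gives
$$S_\eta(X,X)=2,\qquad K_\eta(X,X)=K_X(\eta,\eta)=1.$$
So $\langle A(\eta)X,X\rangle=0$, contrary to (4.2).

*Step 2: some $a_j$ equals $1$.* By Step 1 the null cone of $L$ spans $L$. As $\mathcal R$ lies in one null $\mathbb F$-line, we can choose a null vector $z_0\in L\setminus0$ with $\mathbb Fz_0\cap\mathcal R=0$. Changing its sign if necessary, we may assume that $z_0$ is in the closure of the component of the timelike cone containing the admissible vectors.

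The null subspace $L\cap\mathbb Fz_0$ meets $\mathcal R$ trivially. By Lemma 4.1(a) its dimension is at most $q+1-\rho$. Hence $\dim(W\cap(\mathbb Fz_0)^\perp)\le\dim W-\rho$. By (F1) and (4.4), the restriction of $\Pi$ to the bundle $L$ has at $(w,z_0)$ a kernel of dimension at most
$$(\dim W-\rho)+(q+1-\rho)=c.$$
The total space of $L$ has dimension $c+d$, so the rank there is at least $d$. The rank is $d$ at admissible vectors, so by analyticity it is at most $d$ everywhere.

Thus $\Pi$ maps a neighbourhood of $(w,z_0)$ onto a $d$-dimensional submanifold $\widehat P\subset\mathbb FP^n$. It is transverse to $\partial N$, because $z_0\notin\mathcal R$. The condition that the determinant of the normal Jacobi fields be a multiple of $\theta$ is analytic on the unit timelike vectors of $L$. So $\widehat P\cap N$ also satisfies (4.1).

Take Siegel coordinates with $\Pi(w,z_0)$ at the origin. Let $\mathfrak w=T_0\widehat P\cap\mathfrak v$, and let $\mathfrak u$ be the projection of $T_0\widehat P$ to the $(Z,t)$-space. By Taylor's formula, the dilates of $\widehat P$ converge smoothly on compact sets to
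$$P_\infty=\{(V,\ U+\Xi(V)):V\in\mathfrak w,\ U\in\mathfrak u\},$$
where $\Xi$ is a quadratic map. By transversality, $\mathfrak u$ meets $\{t>0\}$. The dilations are isometries, so $P_\infty\cap N$ satisfies (4.1).

If $\mathfrak u$ were the whole $(Z,t)$-space, we would have $P_\infty\cap N=P_{\mathfrak w}$, and (2.5) would give $\chi=1$. So $\mathfrak u\cap\{t>0\}$ is a proper umbilical submanifold of the line $\{V=0\}$, which is a real hyperbolic half-space. Let $\xi$ be a unit normal to it within this line.

The isometry $V\mapsto-V$ preserves $P_\infty$ and fixes $\xi$. So $\xi$ is normal to $P_\infty$, and $S_\xi$ preserves $\mathfrak u$. On $\mathfrak u$ we have $S_\xi=\lambda I$ for some $\lambda$, and $K_\xi=I$. Hence $1-\lambda\tau+\tau^2$ divides $\chi$. The roots of $\chi$ are imaginary, so $\lambda=0$. We number the $a_j$ so that $a_1=1$.

*Step 3: $P$ is totally geodesic.* Let $\xi$ be a unit normal and suppose that $A(i\xi/a_j)X=0$ with $X\neq0$. Pairing with $\bar X$ gives $K_\xi(X,\bar X)=a_j^2|X|^2$. So $a_j\le1$. For $a_j=1$, the vector $X$ lies in the complexification of
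$$Z_\xi=\{X\in T\cap V_2:S_\xi X=0\}.$$
This space is invariant under $S_\xi$ and $K_\xi$, so $\dim Z_\xi=\mu_1$.

Put $\mu=\sum\mu_j$. By (2.4), $\theta$ vanishes to order $c-1$ at $0$, to order $d+q-2\mu$ at $\pi i/2$, and to order $\mu_j$ where $\tanh t=\pm i/a_j$. Identity (3.1) at $\pi i/4$ reads
$$(c-1)-(d+q-2\mu)=\sum_{j>1}\mu_j\Big(\frac{1+a_j}{1-a_j}+\frac{1-a_j}{1+a_j}\Big)\ge2(\mu-\mu_1).$$
Therefore $c\ge d+q+1-2\mu_1$.

On the other hand, consider the pairs $(\xi,X)$ with $\xi\in\nu$, $\operatorname{rank}K_\xi=\rho$ and $0\ne X\in Z_\xi$. They form a manifold of dimension $c+\mu_1$. The fibres of its projection to $T$ lie in the spaces $\nu\cap\mathbb FX=\nu\cap\mathbb F\xi$, of dimension $q+1-\rho$. So
$$c+\mu_1\le d+q+1-\rho.$$
The two inequalities give $\rho\le\mu_1$. Since $Z_\xi\subset\operatorname{im}K_\xi$, we conclude that
$$\rho=\mu_1,\qquad c=d+q+1-2\rho,\qquad T=Z_\xi\oplus\ker K_\xi .$$
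By (4.2), $S_\xi=0$. So $P$ is totally geodesic, and $K_\xi$ is a projection of rank $\rho$.

By Wolf's classification [Wo], a totally geodesic submanifold of $N$ either lies in a line or is an $\mathbb F'H^k$ for a division subalgebra $\mathbb F'\subset\mathbb F$. Every $\mathbb F$-line spanned by a normal vector meets $T$ nontrivially, so $P$ lies in no hyperplane. Hence $P$ is open in an $\mathbb F'H^n$.

Put $r=\dim\mathbb F'$, so that $d=nr$ and $c=n(q+1-r)$. Summing $K_\xi(X,X)=K_X(\xi,\xi)$ over orthonormal bases of $\nu$ and $T$ gives $c\rho=d(q+1-r)$. Thus $\rho=r$. The equality $c=d+q+1-2\rho$ becomes $(n-1)(q+1-2r)=0$, so $\dim\mathbb F=2\dim\mathbb F'$. $\square$

***Proof of Theorem 1.1.*** The hypersurfaces 1–3 are orbits of cohomogeneity one actions [BT], so they are totally isoparametric. The hypersurfaces in 4 are isoparametric by [DD], or by (2.4) and (2.5).

Conversely, let $M$ be connected and isoparametric. By Propositions 3.2, 6.1 and 6.2, an open piece of $M$ lies in a hypersurface congruent to one in the list. These hypersurfaces are closed and analytic, and $M$ is analytic. So all of $M$ lies in it. $\square$

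***Proof of Theorem 1.3.*** Part (i) follows from the homogeneity just recalled and from Proposition 2.1.

For $\mathbb F=\mathbb O$, the vectors $J_1\xi,\dots,J_7\xi$ form an orthonormal basis of $\xi^\perp$ in $\mathfrak v=\mathbb R^8$. So $G_\xi$ is a projection of rank $\dim\mathfrak w^\perp-1$ for every $\xi$. Part (ii) now follows from (i) and Theorem 1.1.

The equalities in (iii) come from Theorem 1.2. The three strict inclusions are given by Examples (a), (b) and (c) of Section 2. $\square$
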